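\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem*{TheoremMain}{Theorem~\ref{thm:main}}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Claim}[Theorem]{Claim}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem*{Notation}{Notation}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\DD}{\mathbb D}
\newcommand{\MV}{\operatorname{MinVol}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\area}{\operatorname{Area}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\SL}{{\rm SL}(2,\Z)}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
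\newcommand{\fs}{\mathfrak s}

\title{Orbit Loops and Collapse:\\ Zero Minimal Volume without Polarization in Dimension Six}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $M$ be a closed manifold. Cheeger and Gromov showed that the minimal volume of $M$ vanishes if $M$ has a polarized F-structure, and Rong proved the converse in dimension four. We prove that the converse fails in dimension six and in every dimension $n\geq 8$, even up to finite covers and homotopy equivalence. The obstruction is a higher signature, which we compute by transgressing a two-form to the loop space and pulling it back along the orbits. We also show that on a polarized manifold of dimension $4k+2$, Pontryagin classes of degree $4k$ are dual to real combinations of tori.
\end{abstract}

\section{Introduction}

This paper concerns closed manifolds $M$ for which Gromov's minimal volume \cite{Gromov}
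\[
\MV(M)=\inf\{\vol(M,g) : |\sec_g|\leq 1\}
\]
is zero. The standard source of such manifolds is a polarized F-structure, that is, a compatible family of locally free torus actions on finite covers of open subsets of $M$. We use forms on the loop space $LM$ to obstruct these structures, and we show that the minimal volume does not see the obstruction.

Cheeger and Gromov proved that a polarization forces $\MV(M)=0$ \cite{CG1}, and that a manifold with $|\sec|\leq1$ and small volume has an F-structure of positive rank \cite{CG2}. An F-structure of positive rank need not have a polarization. However, the standard example, due to Januszkiewicz \cite[Example~1.9]{CG1}, has nonzero signature, so its minimal volume is positive.

This leaves the question of whether every manifold with $\MV(M)=0$ has a polarized F-structure. The answer is yes in dimensions at most four, where the last case is due to Rong \cite{Rong}. Cheeger and Rong \cite{CR} proved that it is yes in every dimension if the volume collapses with bounded diameter. Song \cite[Section~1.2]{Song}, pointing to \cite[Remark~4.1]{CG1}, expects a negative answer in general. We know of no counterexample in the literature. Our main result gives one only two dimensions above Rong's theorem.

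\begin{TheoremMain}
Let $n=6$ or $n\geq 8$. There is a closed connected oriented $n$-manifold $M$ with $\MV(M)=0$ such that no closed manifold homotopy equivalent to a finite cover of $M$ has an F-structure with a polarization. In particular, $M$ has no polarized F-structure.
\end{TheoremMain}

Polarizations by non-closed subgroups of the local tori are excluded as well. We do not settle dimensions five and seven.

Our obstruction argument resembles the method of Egi, Maeda and Rosenberg \cite{EMR}, who study $\pi_1$ of the isometry group of a circle bundle. A circle action defines a map $a^L\colon M\to LM$. They pull back a Chern--Simons type form by $a^L$, use invariance to turn the integral over each loop into a contraction with the generator, and draw a topological conclusion from Stokes' theorem. Analogous steps appear here for the local actions of a polarization. The outcome is that $\langle p_1(M)\cup b,[M]\rangle=0$ for certain classes $b\in H^2(M,\R)$ that vanish on tori. For global circle actions, vanishing theorems for higher genera go back to Browder and Hsiang \cite{BH}.

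In the six-dimensional example, this number is nonzero. The manifold is polarized away from a codimension two submanifold $S$, which is a torus bundle over a surface. The holonomy of the normal bundle along the fibers of $S$ is a map from the surface to the dual torus, and $\MV(M)$ is bounded by the area of this map. The area is never zero. We make it arbitrarily small by adding handles to the surface \emph{inside the fixed manifold} $M$, and by using the mixing of the monodromy to cancel positive area against negative area. Thus the collapse passes through infinitely many different F-structures.

Section~\ref{sec:back} reviews F-structures and forms on loop spaces. Section~\ref{sec:main} gives the curvature estimates and deduces the main theorem from three propositions. The six-dimensional manifold is built in Section~\ref{sec:example}. In Section~\ref{sec:closed}, we treat structures with closed orbits, where the obstruction takes a general form. Appendices~\ref{app:A} and~\ref{app:B} contain the two technical proofs.

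\begin{Notation}\quad
\begin{enumerate}\itemsep=0pt
\item[(i)] $T=\R^2/\Z^2$ has coordinates $x=(x_1,x_2)$. A matrix in $\SL$ is hyperbolic if its trace has absolute value greater than $2$. We write $A^*$ for the inverse transpose of $A$.
\item[(ii)] For a Hermitian line bundle $\nu$, $D(\nu)$ and $\mathbb S(\nu)$ are the unit disc and circle bundles. Circle fibers have period one. Cohomology is real unless stated otherwise, and $C$ denotes a universal constant.
\end{enumerate}
\end{Notation}

\section{Background material}\label{sec:back}

\subsection{F-structures}

We follow \cite[Section~1]{CG1}. An \emph{F-structure} on a compact manifold consists of a finite open cover $\{U_\alpha\}$, finite normal covers $\tilde U_\alpha\to U_\alpha$, and effective actions of tori $T_\alpha$ on $\tilde U_\alpha$ that are normalized by the deck groups. Each overlap $U_\alpha\cap U_\beta$ is a union of orbits of both actions, and on a common finite cover of it one torus is a subgroup of the other. The generators of the $T_\alpha$-action form a locally constant sheaf $\ft_\alpha$ of commuting vector fields on $U_\alpha$.

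A \emph{polarization} is a choice of nonzero locally constant subsheaves $\fh_\alpha\subset\ft_\alpha$ of constant rank, nested on overlaps, whose nonzero germs do not vanish at their base points. The F-structure is \emph{polarized} if $\fh_\alpha=\ft_\alpha$ is a polarization. A tensor is \emph{invariant} if every $\ft_\alpha$ preserves it. As in \cite[Section~1]{CG1}, we shrink the charts so that there are an invariant metric and a subordinate invariant partition of unity.

We need the following form of the collapsing theorem.

\begin{Theorem}[{\cite[Theorem~3.1 and its proof]{CG1}}]\label{thm:CG}
Let $M'$ be a compact $n$-manifold with a polarized F-structure that consists of a single free circle action near $\partial M'$. Let $\vartheta$ be a connection form on $\partial M'\to S=\partial M'/S^1$, and let $g_S$ be a metric on $S$. There are a constant $\kappa$ and metrics $g_\delta$ on $M'$, for small $\delta>0$, with
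\[
|\sec_{g_\delta}|\leq\kappa,\qquad \vol(M',g_\delta)\leq\kappa\,\delta|\log\delta|^n,
\]
and with $g_\delta=(\log\delta)^2\bigl(dr^2+\delta^2\vartheta^2+g_S\bigr)$ near $\partial M'$.
\end{Theorem}

Here one starts with an invariant metric equal to $dr^2+\vartheta^2+g_S$ on a collar, and works on the double of $M'$. The construction in \cite{CG1} multiplies this metric by $(\log\delta)^2$ and shrinks the orbits of each chart by $\delta^{f_\alpha}$, for invariant cutoff functions $f_\alpha$. Near $\partial M'$ there is only one chart and its cutoff is $1$, which gives the last formula.

\subsection{Forms on loop spaces}

A two-form $\omega$ on $M$ transgresses to the one-form $(\tau\omega)_\gamma(\zeta)=\int_{S^1}\omega(\dot\gamma,\zeta)$ on $LM$. A circle action $a$ with generator $\xi$ gives $a^L\colon M\to LM$, $a^L(m)(t)=a(t,m)$. As in \cite[Section~3.1]{EMR}, if $\omega$ is invariant then the integrand of the pullback is constant along each loop, so
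\begin{equation}\label{eq:trans}
a^{L,*}\tau\omega=\iota_\xi\omega .
\end{equation}
The periods of this one-form are the integrals of $\omega$ over the tori swept out by the action. If $\omega=d\eta$, then $-\tau\omega$ is the differential of the secondary invariant $\gamma\mapsto\int_\gamma\eta$. When $\omega$ is the curvature of a circle bundle, the corresponding secondary invariant is the holonomy.

\section{Circle bundles over torus bundles}\label{sec:main}

In Section~\ref{sec:geom}, we bound the minimal volume by the area of a holonomy map. In Section~\ref{sec:proof}, we state the key propositions and prove Theorem~\ref{thm:main}.

\subsection{Geometry of line bundles over flat torus bundles}\label{sec:geom}

Let $Q$ be a closed connected oriented surface, and let $\varrho$ be an affine action of $\pi_1Q$ on $\R^2$ of the form
\[
\varrho(\gamma)p=\rho(\gamma)^*p+m_\gamma,\qquad \rho(\gamma)\in\SL,\quad m_\gamma\in\Z^2 .
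\]
Let $S=\bigl(\tilde Q\times T\bigr)/\pi_1Q$, where $\pi_1Q$ acts on $T$ by $\rho$. The quotient of $\tilde Q\times T\times\R/\Z$ by
\[
\gamma(y,x,t)=\bigl(\gamma y,\ \rho(\gamma)x,\ t-m_\gamma\cdot\rho(\gamma)x\bigr)
\]
is the circle bundle of a Hermitian line bundle $\nu\to S$.

A \emph{holonomy map} is a $\varrho$-equivariant map $s=(s_1,s_2)\colon\tilde Q\to\R^2$. If $s$ is smooth, then
\[
\vartheta=dt+s_1\,dx_1+s_2\,dx_2
\]
descends to a connection form on $\nu$. Its holonomy along the straight loop of class $m\in\Z^2$ in a fiber of $S$ is $-s\cdot m$. Set
\[
\area(s)=\int_Q|ds_1\wedge ds_2| .
\]
By Stokes' theorem, the signed area $\int_Qds_1\wedge ds_2$ depends only on $\varrho$.

\begin{Lemma}\label{lem:metric}
For every smooth holonomy map $s$ and every $\eta>0$, there is a metric $g_S$ on $S$ with
\[
|\sec|\leq1,\qquad |d\vartheta|\leq2,\qquad|\nabla d\vartheta|\leq1,\qquad \vol(S,g_S)\leq\area(s)+\eta .
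\]
\end{Lemma}

\begin{proof}
Fix a metric $g_Q$ on $Q$ and a smooth family $h_0$ of flat metrics on the fibers of $S\to Q$. For $\mu>0$, define a new family by
\[
h(e,e)=|d(s\cdot e)|^2_{g_Q}+\mu\,h_0(e,e),\qquad e\in\R^2 .
\]
Using the flat horizontal distribution, set $g_\epsilon=\epsilon^{-2}g_Q+\epsilon^2h$. Its volume is $\int_Q\sqrt{\det h}\,d\!\vol_{g_Q}$ for every $\epsilon$. As $\mu\to0$, $h$ tends to the Gram matrix of $ds_1,ds_2$, so the volume tends to $\area(s)$. Fix $\mu$ so that the volume bound holds.

Near $y_0\in Q$, choose coordinates $y$ centered at $y_0$ and orthonormal there. Choose an $h(y_0)$-orthonormal basis $e_1,e_2$ of $\R^2$, with coordinates $x'$. Put $u=y/\epsilon$, $w=\epsilon x'$ and $s_i'=s\cdot e_i$. Then
\[
g_\epsilon=(g_Q)_{ab}(\epsilon u)\,du_a\,du_b+h_{ij}(\epsilon u)\,dw_i\,dw_j,\qquad
d\vartheta=\frac{\partial s_i'}{\partial y_a}(\epsilon u)\,du_a\wedge dw_i ,
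\]
with repeated indices summed. As $\epsilon\to0$, the metric tends to the Euclidean one and $d\vartheta$ tends to a constant form, in $C^2$ and uniformly in $y_0$. Since $|ds_i'|^2\leq h(e_i,e_i)=1$ at $y_0$, we have $|d\vartheta|\leq\sqrt2$. Hence $g_S=g_\epsilon$ works for small $\epsilon$.
\end{proof}

Where $s$ is an immersion, $d\vartheta$ is symplectic, and the metric with $\mu=0$ is compatible with it. It is a semi-flat metric as in \cite{SYZ}, and $\mathbb S(\nu)$ is locally a bundle of the kind studied in \cite{EMR}. The term $\mu h_0$ allows $d\vartheta$ to degenerate.

\begin{Definition}
A decomposition $M=D(\nu)\cup_{\mathbb S(\nu)}M'$ of a closed $6$-manifold is \emph{admissible} if $\nu\to S$ is a finite disjoint union of bundles as above, and $M'$ has a polarized F-structure that consists of the fiber rotation of $\mathbb S(\nu)$ near $\partial M'$.
\end{Definition}

\begin{Lemma}\label{lem:glue}
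For an admissible decomposition and any smooth holonomy map $s$,
\[
\MV(M)\leq C\area(s).
\]
\end{Lemma}

\begin{proof}
Take $g_S$ from Lemma~\ref{lem:metric}, and then $\kappa$, $g_\delta$ from Theorem~\ref{thm:CG}. The metric $\kappa g_\delta$ on $M'$ has $|\sec|\leq1$, and its volume tends to zero with $\delta$. It is a product near the boundary, with cross-section $\lambda^2\delta^2\vartheta^2+\lambda^2g_S$, where $\lambda=\sqrt\kappa\,|\log\delta|$.

On $D(\nu)$ we use a metric
\[
dr^2+\varphi(r)^2\vartheta^2+\psi(r)^2g_S,\qquad 0\leq r\leq r_1+2,
\]
where $e^{-5r_1}=\lambda\delta$. By the Gauss, Codazzi and O'Neill formulas (compare \cite[Lemma~3.3]{EMR}), its curvature components in an adapted orthonormal frame are universal combinations of
\begin{equation}\label{eq:curv}
\frac{\varphi''}{\varphi},\quad\frac{\psi''}{\psi},\quad\frac{\psi'^2}{\psi^2},\quad\frac{\varphi'\psi'}{\varphi\psi},\quad
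\frac{R_S}{\psi^2},\quad\frac{\varphi^2}{\psi^4}\,d\vartheta\otimes d\vartheta,\quad\frac{\varphi}{\psi^3}\nabla d\vartheta,\quad
\frac{\varphi'}{\psi^2}\,d\vartheta,\quad\frac{\varphi\psi'}{\psi^3}\,d\vartheta .
\end{equation}
On $[0,1]$, let $\psi=1$, and let $\varphi$ be a fixed function, positive for $r>0$, equal to $2\pi r$ near $0$ and to $e^{-5r}$ near $1$. For $r\geq1$, we choose $\log\varphi$ and $\log\psi$ with universally bounded first and second derivatives, as follows.
\begin{itemize}\itemsep=0pt
\item $\varphi=e^{-5r}$ up to $r_1-1$, and $\varphi=\lambda\delta$ after $r_1+1$.
\item $0\leq(\log\psi)'\leq1$, and $\psi=\lambda$ after $\log\lambda+3$.
\end{itemize}
For small $\delta$ we have $r_1>\log\lambda+3$, so this metric fits smoothly with $\kappa g_\delta$. All terms in \eqref{eq:curv} are universally bounded. Since $\varphi\psi^4\leq Ce^{-r}$, the volume of $D(\nu)$ is at most $C\vol(S,g_S)$. Rescale by a universal constant, let $\delta\to0$, and then let $\eta\to0$.
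\end{proof}

A \emph{stabilization} of $(Q,\varrho)$ is a pair $(Q',\varrho')$ obtained as follows. Replace a closed disc $D\subset Q$ by a compact connected oriented surface $D'$ with one boundary circle. Then pull $\varrho$ back by a map $Q'\to Q$ that is the identity outside $D'$ and sends $D'$ to $D$. Let $\nu'\to S'$ be the associated bundle. It is obtained from $\nu$ by replacing the trivial bundle over $D\times T$ with the trivial bundle over $D'\times T$.

The next lemma says that a stabilization can be performed without changing $M$.

\begin{Lemma}\label{lem:stab}
Let $M=D(\nu)\cup M'$ be admissible, and stabilize a component of $Q$. Then $M$ also has an admissible decomposition $M=D(\nu')\cup M''$.
\end{Lemma}

\begin{proof}
The part of $D(\nu)$ over $D$ is $N\times T$, where $N=D\times\DD$ and $\DD\subset\mathbb C$ is the unit disc. The fiber rotation acts on $\DD$. Let $D_1\subset\operatorname{int}D$ be a smaller closed disc, and set $N_1=D_1\times\{|z|\leq\frac12\}$.

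Embed $D'$ in $D\times\bigl(-\frac12,\frac12\bigr)\subset N$ by adding handles to $D\times\{0\}$ over the interior of $D_1$. Its normal bundle in $N$ is framed by its unit normal in $D\times\R$ and by the imaginary direction. This framing is standard near $\overline{D\setminus D_1}$. So replacing $D\times T$ by $D'\times T$ in the zero section gives an embedding $S'\subset M$ with normal bundle $\nu'$.

Let $\mathcal N$ be a thin open tubular neighborhood of $D'$ in $N$ that is standard near $\overline{D\setminus D_1}$ and otherwise lies in $N_1$. The rotation of $\mathcal N$ agrees with the rotation of $\DD$ on $\mathcal N\setminus N_1$. Together they give a circle action on the open set $O=(N\setminus N_1)\cup\mathcal N$, free outside $D'$. The set $D'\cup\partial N$ is compact, invariant and contained in $O$. By averaging, there is a smooth $\chi\colon N\to[0,1]$ that is invariant on $O$, equal to $0$ near $D'\cup\partial N$, and equal to $1$ near $N\setminus O$. Regard $\chi$ as a function on $N\times T$, and extend it by zero to $M$.

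Let $M''$ be the complement of a small tube around $S'$. We give it the following charts:
\begin{itemize}\itemsep=0pt
\item On $\bigl\{\chi<\frac12\bigr\}$, use the structure of $M'$ and the circle action. The latter is the one just constructed on $O\times T$, and is the fiber rotation on the rest of $D(\nu)$.
\item On $\bigl\{\frac14<\chi<\frac34\bigr\}$, use the action of $S^1\times T$.
\item On $\bigl\{\chi>\frac12\bigr\}$, use the action of $T$.
\end{itemize}
The new actions are free on $M''$. The first and third sets are disjoint, and the other overlaps are unions of orbits with nested tori. Near $\partial M''$ only the rotation of $\nu'$ is present.
\end{proof}

\subsection{The main result}\label{sec:proof}

\begin{Theorem}\label{thm:main}
Let $n=6$ or $n\geq 8$. There is a closed connected oriented $n$-manifold $M$ with $\MV(M)=0$ such that no closed manifold homotopy equivalent to a finite cover of $M$ has an F-structure with a polarization.
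\end{Theorem}

We first define the obstruction. Fix a free subgroup $F\subset\SL$ of rank two whose nontrivial elements are all hyperbolic. For example, high powers of two hyperbolic matrices without a common eigenline generate such a Schottky group. Set
\[
\pi=\Z^2\rtimes F,\qquad B=\HH^2/F,\qquad Y=\bigl(\HH^2\times T\bigr)/F .
\]
Then $Y$ is a noncompact $4$-manifold and a classifying space for $\pi$.

Let $V$ be $\R^2$ with $A\in F$ acting by $A^*$. Since $V$ has no invariant vectors, $H^1(B;V)=H^1(F;V)$ has dimension two. Choose a closed $V$-valued one-form $\beta=(\beta_1,\beta_2)$ on $B$ that represents a nonzero rational class. Let $b\in H^2(Y)$ be the class of
\[
\omega_Y=\beta_1\wedge dx_1+\beta_2\wedge dx_2 .
\]

\begin{Lemma}\label{lem:b}
The class $b$ vanishes on every subgroup of $\pi$ whose image in $F$ is cyclic or trivial. In particular, it vanishes on every map $T^2\to Y$.
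\end{Lemma}

\begin{proof}
For $A\in F\setminus\{1\}$, the matrix $A^*-1$ is invertible, so $H^1(\langle A\rangle;V)=0$. Thus $\beta=du$ on $\HH^2/\langle A\rangle$ for a section $u$ of the flat bundle, and $\omega_Y=d(u\cdot dx)$ on the corresponding cover of $Y$. The last statement holds because abelian subgroups of $F$ are cyclic.
\end{proof}

The following is proved in Appendix~\ref{app:A}.

\begin{Proposition}\label{prop:obstr}
Let $M$ be a closed oriented manifold that has an F-structure with a polarization. Let $f\colon M\to Y$ be a map, and let $P$ be a polynomial in the real Pontryagin classes of $M$. Let $v$ be either $1$ or the pullback of the volume class under a map from $M$ to a closed oriented hyperbolic manifold $X$ of dimension $j\geq2$. Then
\[
\langle P\cup v\cup f^*b,[M]\rangle=0 .
\]
\end{Proposition}

Call $\varrho$ \emph{balanced} if its signed area is zero, and its image contains both a nonzero translation and an element with hyperbolic linear part.

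\begin{Claim}\label{claim}
If $\varrho$ is balanced, then for every $\epsilon>0$ some stabilization of $(Q,\varrho)$ has a smooth holonomy map of area less than $\epsilon$.
\end{Claim}

The proof is in Appendix~\ref{app:B}.

\begin{Proposition}\label{prop:collapse}
If $M^6$ has an admissible decomposition in which $\varrho$ is balanced on every component of $Q$, then $\MV(M)=0$.
\end{Proposition}

\begin{proof}
Stabilize each component as in Claim~\ref{claim}. By Lemma~\ref{lem:stab}, this gives admissible decompositions of the same manifold $M$ with holonomy maps of arbitrarily small area. Now apply Lemma~\ref{lem:glue}.
\end{proof}

The last ingredient is proved in Section~\ref{sec:example}.

\begin{Proposition}\label{prop:exist}
There are a closed connected oriented manifold $M^6$ satisfying the hypothesis of Proposition~\ref{prop:collapse} and a map $f\colon M^6\to Y$ with $\langle p_1(M^6)\cup f^*b,[M^6]\rangle\neq0$.
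\end{Proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}, assuming Propositions~\ref{prop:obstr}, \ref{prop:exist} and Claim~\ref{claim}]
For $n=6$, take $M=M^6$ and $v=1$. For $n\geq8$, take $M=M^6\times X$, where $X$ is a closed connected oriented hyperbolic manifold of dimension $n-6$, and let $v$ be the volume class of $X$. By Proposition~\ref{prop:collapse} and the use of product metrics, $\MV(M)=0$. In both cases,
\begin{equation}\label{eq:number}
\langle p_1(M)\cup v\cup f^*b,[M]\rangle\neq0 .
\end{equation}
Passing to a finite cover multiplies this number by the degree.

Since $p_1=3L_1$, the number is three times a higher signature for the group $\pi$ or $\pi\times\pi_1X$. These groups are finitely generated and linear over $\R$. By the Novikov conjecture for linear groups \cite{GHW}, their higher signatures are oriented homotopy invariants. So \eqref{eq:number} holds on every closed manifold homotopy equivalent to a finite cover of $M$. By Proposition~\ref{prop:obstr}, none of these has a polarization.
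\end{proof}

The Novikov conjecture is used only for the statement about homotopy equivalences.

\begin{Remark}
By \cite{CR}, the diameters tend to infinity along every volume collapse of $M$ with $|\sec|\leq 1$. Thus the diameter bound in that theorem cannot be removed in dimension six. Products give nothing in dimension seven, since $M^6\times S^1$ has a free circle action.
\end{Remark}

\section{The six-dimensional example}\label{sec:example}

We prove Proposition~\ref{prop:exist}. We first choose the bundle $\nu$, and then fill in its circle bundle by a polarized manifold.

\subsection{The line bundle}

Let $Q$ have genus two. Choose a smooth map $q\colon Q\to B$ inducing a surjection $\rho\colon\pi_1Q\to F$. Then $S$ is the pullback of $Y\to B$, so it comes with a map $f\colon S\to Y$.

By Poincar\'e duality, the symmetric rational form
\[
(\sigma,\sigma')=\int_Q\bigl(\sigma_1\wedge\sigma_2'-\sigma_2\wedge\sigma_1'\bigr)
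\]
on $H^1(Q;V)$ is nondegenerate. It vanishes on $q^*H^1(B;V)$, because $H^2(B)=0$. The class $\beta_Q=[q^*\beta]$ is nonzero, because $\rho$ is onto. Choose a rational class $\sigma_0$ with $(\sigma_0,\beta_Q)\neq0$. A suitable positive multiple $\sigma$ of
\[
\sigma_0-\frac{(\sigma_0,\sigma_0)}{2(\sigma_0,\beta_Q)}\,\beta_Q
\]
is represented by a cocycle $\gamma\mapsto m_\gamma\in\Z^2$, and satisfies
\begin{equation}\label{eq:sigma}
(\sigma,\sigma)=0,\qquad(\sigma,\beta_Q)\neq0 .
\end{equation}
This cocycle defines $\varrho$ and $\nu$, and every smooth holonomy map has $[ds]=\sigma$.

\begin{Lemma}\label{lem:S}
The action $\varrho$ is balanced. Moreover,
\[
p_1(S)=0,\qquad c_1(\nu)^2=0,\qquad\langle c_1(\nu)\cup f^*b,[S]\rangle\neq0 .
\]
\end{Lemma}

\begin{proof}
The signed area is $\frac12(\sigma,\sigma)=0$, and the linear parts include hyperbolic matrices. If the image of $\varrho$ contained no nonzero translation, then $\varrho$ would factor through $F$. Then $\sigma$ would lie in $q^*H^1(B;V)$, contrary to \eqref{eq:sigma}. So $\varrho$ is balanced.

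The bundle $TS$ is the sum of a flat bundle and the pullback of $TQ$, so $p_1(S)=0$. Up to sign, $c_1(\nu)$ is represented by $d\vartheta=ds_1\wedge dx_1+ds_2\wedge dx_2$. Integrating over the fibers gives
\[
\int_Sd\vartheta\wedge d\vartheta=-(\sigma,\sigma),\qquad\int_Sd\vartheta\wedge f^*\omega_Y=-(\sigma,\beta_Q),
\]
and the lemma follows from \eqref{eq:sigma}.
\end{proof}

\subsection{An auxiliary four-manifold}

We use a variant of Januszkiewicz's example. The abelianization of $\SL$ is $\Z/12$, so $\left(\begin{smallmatrix}1&12\\0&1\end{smallmatrix}\right)$ is a product of commutators. It is therefore the boundary monodromy of a flat $T$-bundle $R$ over a compact oriented surface with one boundary circle.

Translation in $x_1$ is a free circle action on $\partial R$. It identifies $\partial R$ with $\mathbb S(\nu_0)$, for a line bundle $\nu_0$ over a two-torus $T_0$. We orient $T_0$ so that $\nu_0$ has degree $12$. Set
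\[
J=D(\nu_0)\cup_{\partial R}R .
\]

\begin{Lemma}\label{lem:J}
$\sign(J)\neq0$.
\end{Lemma}

\begin{proof}
Glue to $R$, with the appropriate orientation, a neighborhood of a singular elliptic fiber of type $I_{12}$. This neighborhood has signature $-11$. The result is a closed genus one Lefschetz fibration with twelve critical points, so its signature is $-\frac23\cdot12=-8$. By Novikov additivity, $\sign(R)=\pm3$, in agreement with Meyer's formula \cite{Meyer}. Since $\sign(D(\nu_0))=\pm1$, the sum is nonzero.
\end{proof}

\subsection{The manifold and its higher signature}

\begin{proof}[Proof of Proposition~\ref{prop:exist}]
Let $c=f_*(c_1(\nu)\cap[S])\in H_2(Y,\Z)$. By Lemma~\ref{lem:S}, $\langle b,c\rangle\neq0$.

Consider closed oriented $4$-manifolds with a map to $Y$ and a line bundle. By Thom's theorem, their bordism group is rationally
\[
\Omega_4^{\rm SO}(Y\times\mathbb{CP}^\infty)\otimes\mathbb Q=H_4(Y,\mathbb Q)\oplus H_2(Y,\mathbb Q)\oplus\mathbb Q\oplus\mathbb Q .
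\]
The four coordinates are the images of the fundamental class and of the dual of $c_1$, the number $c_1^2$, and the number $p_1$. Here $H_4(Y,\mathbb Q)=0$. By Lemma~\ref{lem:S}, the coordinates of $(S,f,\nu)$ are $(0,c,0,0)$. For a closed oriented surface $\Sigma\to Y$, the manifold $\Sigma\times T_0$ with the bundle $\nu_0$ has coordinates $(0,12[\Sigma],0,0)$.

Hence there are an integer $k\geq1$, a surface $\Sigma\to Y$ representing $kc$, and an oriented bordism $(Z,f_Z,\nu_Z)$ from $12k$ copies of $(S,f,\nu)$ to $\Sigma\times T_0$. Define
\[
M^6=\Bigl(\coprod_{12k}D(\nu)\Bigr)\ \cup\ \mathbb S(\nu_Z)\ \cup\ (\Sigma\times R).
\]
The maps $f$, $f_Z$ and $\Sigma\to Y$ fit together to give a map $f\colon M^6\to Y$.

The fiber rotation acts freely on $\mathbb S(\nu_Z)$. The torus bundle $\Sigma\times R$ has free local $T$-actions by translation. On a collar of $\Sigma\times\partial R$, the rotation is the translation in $x_1$, so the tori are nested. Thus $\mathbb S(\nu_Z)\cup(\Sigma\times R)$ is polarized, and the decomposition is admissible. It is balanced by Lemma~\ref{lem:S}.

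Attach $D(\nu_Z)$ to $\Sigma\times J\times[0,1]$ along $\Sigma\times D(\nu_0)\times\{1\}$. This gives an oriented bordism over $Y$ from $\Sigma\times J$ to $M^6$. By Stokes' theorem and Lemma~\ref{lem:J},
\[
\langle p_1(M^6)\cup f^*b,[M^6]\rangle=\pm3\sign(J)\,k\,\langle b,c\rangle\neq0 .
\]
If $M^6$ is disconnected, we keep a component on which this number is nonzero.
\end{proof}

\section{The case of closed orbits}\label{sec:closed}

For a polarized F-structure, the particular group $\pi$ plays no role in the obstruction.

\begin{Theorem}\label{thm:tori}
Let $M$ be a closed oriented $(4k+2)$-manifold with a polarized F-structure. Let $P\in H^{4k}(M)$ be a polynomial in the Pontryagin classes. Then $P\cap[M]\in H_2(M,\R)$ is a real linear combination of classes of maps $T^2\to M$.
\end{Theorem}

\begin{proof}
By duality, it suffices to prove that $\langle P\cup b',[M]\rangle=0$ for every $b'\in H^2(M)$ that vanishes on all tori. Appendix~\ref{app:A} uses only two properties of $f^*b$: its vanishing on tori, and the conclusion of Lemma~\ref{lem:exact}. We check the latter for $b'$.

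In the notation of that lemma, $\fl$ now has closed orbits. So on a cover of degree at most two of each component of $U$, it is generated by a circle action. By \eqref{eq:trans}, the periods of $\iota_\xi\omega$ on this cover are values of $b'$ on tori, so $\iota_\xi\omega$ is exact there. Averaging a primitive over the deck group gives the required section $\phi$ of $\fl^*$.
\end{proof}

\appendix

\section{The proof of Proposition~\ref{prop:obstr}}\label{app:A}

We find representatives of $P\cup v$ and $f^*b$ whose product vanishes at every point. We may assume that $f$ is smooth.

\subsection{An invariant two-form}

\begin{Lemma}\label{lem:inv}
After the charts are shrunk, $f^*b$ has an invariant representative $\omega$. Every invariant representative satisfies $\omega(\xi,\xi')=0$ for all $\xi,\xi'\in\ft_\alpha$.
\end{Lemma}

\begin{proof}
Choose an inner product on the Lie algebra of $T_\alpha$ that is invariant under the deck group. Let $\mathcal D_\alpha$ be the Dirichlet domain of the integer lattice, with measure normalized to one. The operator
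\[
K_\alpha\omega=\int_{\mathcal D_\alpha}\int_0^1\iota_\xi\exp(t\xi)^*\omega\,dt\,d\xi
\]
descends to $U_\alpha$. For closed $\omega$, the form $\omega+dK_\alpha\omega$ is the $T_\alpha$-average of $\omega$.

Let $\{\chi^0_\alpha\}$ be an invariant partition of unity with $N$ members. The sets $U_\alpha'=\{\chi^0_\alpha>1/(2N)\}$ cover $M$, and they are unions of orbits of all the actions. Let $\psi_\alpha$ be a function of $\chi_\alpha^0$ that equals $1$ on $U'_\alpha$ and has compact support in $U_\alpha$. For each $\alpha$ in turn, replace $\omega$ by $\omega+d(\psi_\alpha K_\alpha\omega)$. This step makes $\omega$ invariant under $\ft_\alpha$ on $U'_\alpha$. It preserves $\ft_\beta$-invariance on $U'_\beta$, since the local actions commute and $\psi_\alpha$ is invariant. Finally, replace $U_\alpha$ by $U'_\alpha$.

If $\xi$, $\xi'$ lie in the integer lattice, then $\omega(\xi,\xi')$ is constant on each orbit. It therefore equals the integral of $\omega$ over a torus, which is zero by Lemma~\ref{lem:b}. The general case follows by bilinearity.
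\end{proof}

Taking further functions of the $\chi^0_\alpha$ and normalizing, we obtain an invariant partition of unity $\{\chi_\alpha\}$ for the new charts. We also obtain invariant functions $\chi'_\alpha$, compactly supported in $U_\alpha$ and equal to $1$ near $\supp\chi_\alpha$.

For $x\in M$, let $\fh(x)$ be the smallest of the $\fh_\alpha$ with $x\in\supp\chi_\alpha$. An element of $\fh(x)$ is the germ of a section of $\fh_\alpha$, for every $\alpha$ such that $\chi_\alpha$ is not identically zero near $x$.

\subsection{A horizontal representative of $P\cup v$}

\begin{Lemma}\label{lem:hor}
$P\cup v$ has a representative $\Theta$ such that $\iota_\xi\Theta=0$ at $x$, for all $x\in M$ and $\xi\in\fh(x)$.
\end{Lemma}

\begin{proof}
For $P$ we use Bott's modification of the connection \cite{Bott}, as in \cite{CG1}. Let $\nabla$ be the Levi-Civita connection of an invariant metric. For a tangent vector $\zeta$ on $U_\alpha$, let $\xi_\zeta$ be the germ of a section of $\fh_\alpha$ whose value is the orthogonal projection of $\zeta$ to $\fh_\alpha$. Set
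\[
\nabla^\alpha_\zeta\zeta'=\nabla_\zeta\zeta'-\nabla_{\zeta'}\xi_\zeta,\qquad \nabla'=\sum_\alpha\chi_\alpha\nabla^\alpha .
\]
Each $\nabla^\alpha$ is invariant, and $\nabla^\alpha_\xi=\mathcal L_\xi$ for $\xi\in\fh_\alpha$. So for $\xi\in\fh(x)$, we have $\mathcal L_\xi\nabla'=0$ and $\nabla'_\xi=\mathcal L_\xi$ near $x$. The curvature of $\nabla'$ then satisfies
\[
\Omega'(\xi,\zeta)=[\mathcal L_\xi,\nabla'_\zeta]-\nabla'_{[\xi,\zeta]}=0 .
\]
Hence $\iota_\xi$ annihilates the Pontryagin forms of $\nabla'$.

For $v$ we use the nerve argument behind Gromov's vanishing theorem \cite{Gromov}. Cover $\supp\chi_\alpha$ by finitely many connected invariant tubes $W_{\alpha i}\subset U_\alpha$ around $T_\alpha$-orbits. Write $\chi_\alpha=\sum_i\psi_{\alpha i}$, where $\psi_{\alpha i}\geq0$ is $T_\alpha$-invariant and compactly supported in $W_{\alpha i}$. The group $\pi_1W_{\alpha i}$ is virtually abelian. So its image in $\pi_1X$ is cyclic or trivial, and fixes a point of the closed ball $\overline{\HH}{}^j$.

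On the $\pi_1X$-cover of $M$, we can therefore assign a point of $\overline{\HH}{}^j$ to each component of the preimage of each tube, equivariantly. Summing the lifts of the $\psi_{\alpha i}$ with a given label gives a locally finite equivariant partition of unity $\{\psi_z\}$, indexed by $z\in\overline{\HH}{}^j$. The signed volume ${\rm Vol}$ of geodesic simplices is an invariant cocycle on $\overline{\HH}{}^j$. So
\[
\sum_{z_0,\dots,z_j}{\rm Vol}(z_0,\dots,z_j)\,\psi_{z_0}\,d\psi_{z_1}\wedge\dots\wedge d\psi_{z_j}
\]
descends to a closed form on $M$. Its class does not depend on the equivariant partition of unity, since any two are joined by a linear homotopy. For a partition pulled back from $\HH^j$ and indexed by one orbit, it is the \v Cech--de Rham form of the volume cocycle. Thus it represents $v$. Near $x$, every $\psi_z$ is constant along $\fh(x)$, so $\iota_\xi$ annihilates this form too.
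\end{proof}

\subsection{Transgression along the one-dimensional orbits}

Let $U$ be the union of the charts with $\dim\fh_\alpha=1$. By nesting, these $\fh_\alpha$ glue to a flat line bundle $\fl$ on $U$, which lies in every $\fh_\beta$ on $U\cap U_\beta$. The map $\xi\mapsto\iota_\xi\omega$ is a closed one-form with values in $\fl^*$. It is the local version of \eqref{eq:trans}.

\begin{Lemma}\label{lem:exact}
There is a section $\phi$ of $\fl^*$ over $U$ such that $d(\phi(\xi))=\iota_\xi\omega$ for all locally constant sections $\xi$ of $\fl$.
\end{Lemma}

\begin{proof}
We may assume that $U$ is connected. Let $\fs\supset\fl$ be the sheaf that generates the closure of the flow of $\fl$ in each of the rank one charts. These closures agree on overlaps, because there one torus is a closed subgroup of the other. On the universal cover $\tilde U$, the sheaf $\fs$ becomes a vector space of complete commuting Killing fields, normalized by $\Gamma=\pi_1U$.

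Let $\Lambda\subset\fs$ consist of the fields whose time one map is a deck transformation. An isometry of $\tilde U$ is determined by its restriction to an open set, so $\Lambda$ contains the integer lattice of the closure torus in any one chart. It is discrete, since the torus actions are effective. Thus $\Lambda$ is a lattice, and $\fl$ is dense in the torus $\fs/\Lambda$. The image $A\subset\pi$ of $\Lambda$ is an abelian normal subgroup of $f_*\Gamma$.

We claim that $\omega$ has a $\Lambda$-invariant primitive $\eta$ on $\tilde U$ such that, for each $\gamma\in\Gamma$, the form $\gamma^*\eta-\eta$ is the differential of a $\Lambda$-invariant function. Let $H$ be the image of $\Gamma$ in $F$. There are three cases.
\begin{enumerate}\itemsep=0pt
\item[(a)] $A\not\subset\Z^2$. The free group $H$ has a nontrivial abelian normal subgroup, so it is cyclic.
\item[(b)] $A\subset\Z^2$ and $A\neq0$. The map $\Lambda\to A$ extends to a nonzero $\Gamma$-equivariant linear map $\fs\to\R^2$. Its kernel is a proper rational subspace, so it does not contain $\fl$. Hence $H$ preserves a line. It is then solvable, so it is cyclic or trivial.
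\item[(c)] $A=0$. The lift $\tilde f\colon\tilde U\to\tilde Y$ is $\Lambda$-invariant.
\end{enumerate}
In cases (a) and (b), $\omega$ is exact on $U$ by Lemma~\ref{lem:b}, and we lift a primitive. In case (c), write $\omega=f^*\omega_Y+d\mu$, and choose a primitive $\eta_Y$ of $\omega_Y$ on the contractible manifold $\tilde Y$. Then $\eta=\tilde f^*\eta_Y+\mu$ works, since $\gamma^*\eta-\eta$ is the pullback by $\tilde f$ of an exact form. This proves the claim.

Let $\bar\eta$ be the average of $\eta$ over $\fs/\Lambda$. It is an $\fs$-invariant primitive of $\omega$. Each $\gamma^*\bar\eta-\bar\eta$ is the differential of an $\fs$-invariant function, so it vanishes on $\fs$. Therefore $\phi(\xi)=-\bar\eta(\xi)$ descends to a section of $\fl^*$ over $U$. By Cartan's formula, $d(\phi(\xi))=\iota_\xi d\bar\eta=\iota_\xi\omega$.
\end{proof}

\subsection{Vanishing of the integrand}

The section $\phi$ is invariant, because $\xi'(\phi(\xi))=\omega(\xi,\xi')=0$ for $\xi'\in\ft_\beta$, by Lemma~\ref{lem:inv}. Let $\theta\in\Omega^1(U;\fl)$ be the orthogonal projection to $\fl$, and set
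\[
\chi=1-\prod_{\dim\fh_\alpha=1}(1-\chi'_\alpha),\qquad\omega'=\omega+d\bigl(\chi\,\phi(\theta)\bigr).
\]
Then $\omega'$ is an invariant representative of $f^*b$. We show that the top degree form $\Theta\wedge\omega'$ vanishes at each $x\in M$.

If $\dim\fh(x)=1$, then $\chi=1$ near $x$. For $\xi\in\fl$, Lemma~\ref{lem:exact} gives
\[
\iota_\xi\omega'=\iota_\xi\omega-d(\phi(\xi))=0 .
\]
By Lemma~\ref{lem:hor}, the nonzero vector $\xi(x)$ annihilates $\Theta\wedge\omega'$.

If $\dim\fh(x)\geq2$, choose independent $\xi,\xi'\in\fh(x)$. Their values at $x$ are independent. By Lemmas~\ref{lem:hor} and~\ref{lem:inv},
\[
\iota_{\xi'}\iota_\xi(\Theta\wedge\omega')=\omega'(\xi,\xi')\,\Theta=0 .
\]
In both cases $\Theta\wedge\omega'$ is zero at $x$. Proposition~\ref{prop:obstr} now follows from Stokes' theorem.\qed

\section{Proof of Claim~\ref{claim}}\label{app:B}

Let $G$ be the image of $\varrho$. Let $\mathcal S$ be the group of integer combinations of indicator functions of triangles in $\R^2$, modulo null sets. The group $G$ acts on $\mathcal S$, preserving integrals and $L^1$ norms.

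\subsection{Winding functions}

Present $Q$ as a polygon $\Pi\subset\tilde Q$ whose sides are paired by generators $\gamma_i$ of $\pi_1Q$, and put $g_i=\varrho(\gamma_i)$. Fix the image of one vertex. An equivariant piecewise linear map on the one-skeleton is then a choice of polygonal paths $\ell_i$ with prescribed endpoints. The boundary of $\Pi$ maps to a closed polygonal curve $\ell$, which equals $\sum_i(\ell_i-g_i\ell_i)$ as a chain for suitable orientations of the sides. Let $w\in\mathcal S$ be its winding function. By Stokes' theorem, $\int w$ is the signed area, which is zero.

Every $u\in\mathcal S$ is the winding function of a polygonal loop with any given base point. Inserting this loop in $\ell_i$ changes $w$ by $(1-g_i)u$. So we can realize every element of the coset $w+\mathcal B$, where $\mathcal B=\sum_i(1-g_i)\mathcal S$. The identities
\[
1-gg'=(1-g)g'+(1-g'),\qquad 1-g^{-1}=-(1-g)g^{-1}
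\]
show that $\mathcal B$ contains $(1-g)\mathcal S$ for every $g\in G$.

\subsection{Cancellation by mixing}

We show that $w+\mathcal B$ contains functions of arbitrarily small $L^1$ norm. This is the usual exhaustion argument of ergodic theory.

Choose $g\in G$ with hyperbolic linear part. The translations in $G$ form a nonzero subgroup $L\subset\Z^2$ invariant under this matrix. A hyperbolic matrix has no rational eigenline, so $L$ has rank two. Thus $g$ induces a hyperbolic affine map of the torus $\R^2/L$, and such a map is mixing. Let $A_0$ be the area of this torus.

Modulo $\mathcal B$, we may move $w$ into a fundamental parallelogram of $L$, and regard it as a function on $\R^2/L$. We may then add $1_{g^nE}-1_E$ for any polygonal set $E$ in the torus and any $n$. Fix an integer $m\geq\|w\|_\infty$, and put $E_\pm=\{\pm w>0\}$. Since $\int w=0$, we have $|E_\pm|\geq\|w\|_1/(2m)$. By mixing, there is an $n$ such that $E=E_+\cap g^{-n}E_-$ satisfies
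\[
|E|\geq\frac{|E_+||E_-|}{2A_0}\geq\frac{\|w\|_1^2}{8m^2A_0}.
\]
The function $w'=w-1_E+1_{g^nE}$ has integral zero and $\|w'\|_\infty\leq m$, and
\[
\|w'\|_1=\|w\|_1-2|E|\leq\|w\|_1-\frac{\|w\|_1^2}{4m^2A_0}.
\]
Under iteration the norms decrease to zero. We may therefore choose the $\ell_i$ so that $\|w\|_1<\epsilon$.

\subsection{Filling the curve}

Let $D\subset\operatorname{int}\Pi$ be a slightly smaller disc. Extend the map from $\partial\Pi$ to $\Pi\setminus\operatorname{int}D$ by the radial retraction. This extension has area zero, and it maps $\partial D$ to $\ell$.

Triangulate a large triangle in $\R^2$ so that $\ell$ lies in the one-skeleton $K^1$. Then $w$ is constant on each triangle $\Delta$, and
\[
[\ell]=\sum_\Delta w(\Delta)[\partial\Delta]\quad\text{in }H_1\bigl(K^1,\Z\bigr).
\]
So there is a compact connected oriented surface with a piecewise linear map to $K^1$, whose boundary consists of $\ell$ and $|w(\Delta)|$ suitably oriented copies of each $\partial\Delta$. Cap off these copies with the triangles. This gives a surface $D'$ with one boundary circle, and a Lipschitz map $D'\to\R^2$ that extends $\ell$ and has area $\|w\|_1$.

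Replacing $D$ by $D'$ yields a stabilization with a Lipschitz holonomy map of area less than $\epsilon$. Holonomy maps are sections of an affine bundle over $Q'$, so this map is a $W^{1,2}$ limit of smooth ones. The area is continuous in $W^{1,2}$, which proves the claim.\qed

\end{document}
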